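\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{The asymptotic length of double-base representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The span of an integer $n$ is the least number of terms $\pm 2^a3^b$ whose sum
is $n$. Dimitrov and Howe showed that the span is infinitely often greater than
a constant times $\log n/(\log\log n\log\log\log n)$. We prove that almost all
$n$ have span $(1+o(1))\log n/\log\log n$, and that the smallest positive
integer of span $r$ is $r^{(1+o(1))r}$. No restriction is placed on the sizes
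of the terms.

These results follow from a sharp estimate for unit equations in many
variables. For a fixed set of $\rho\ge2$ primes, we show that the largest
possible number of nondegenerate solutions of a unit equation in $d$ unknowns
with rational coefficients is $d^{(\rho+o(1))d}$.
\end{abstract}

\maketitle

\section{Introduction}

Call the numbers $\pm2^a3^b$, with $a,b\ge0$, the \emph{$\{2,3\}$-integers}.
A \emph{double-base representation} of $n$ is a way of writing $n$ as a sum of
$\{2,3\}$-integers. Following Dimitrov and Howe~\cite{DH}, we write $s(n)$ for
the \emph{span} of $n$, the least number of summands in such a representation,
and $S(r)$ for the smallest positive integer of span $r$.

Dimitrov, Jullien, and Miller~\cite{DJM} proved that
$s(n)=O(\log n/\log\log n)$. In the other direction, the main theorem
of~\cite{DH} says that for some $c>0$ we have
\[
 s(n)>\frac{c\log n}{\log\log n\,\log\log\log n}
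\]
for infinitely many $n$. Lower bounds are difficult because the summands may be
far larger than $n$. We remove the factor $\log\log\log n$, determine the best
constant, and show that the resulting bound holds for almost all $n$.

\begin{theorem}
\label{T:span}
We have $s(n)\le(1+o(1))\log n/\log\log n$ as $n\to\infty$. For each fixed
$\alpha$ with $0<\alpha<1$ we have
\[
 \#\Bigl\{1\le n\le N : s(n)\le\frac{\alpha\log N}{\log\log N}\Bigr\}
 =N^{\alpha+o(1)}.
\]
In particular, $s(n)\sim\log n/\log\log n$ on a set of density $1$.
\end{theorem}

\begin{theorem}
\label{T:smallest}
We have $S(r)=r^{(1+o(1))r}$ as $r\to\infty$.
\end{theorem}

We deduce both statements from a theorem on unit equations. Let $P$ be a finite
set of primes, and let $\Gamma$ be the subgroup of $\QQ^*$ generated by $-1$
and $P$. A solution of
\begin{equation}
\label{EQ:unit}
 a_1y_1+\cdots+a_dy_d=1,\qquad y_1,\ldots,y_d\in\Gamma,
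\end{equation}
is \emph{nondegenerate} if no nonempty subsum of the left side vanishes. Let
$A(d)$ be the maximum number of nondegenerate solutions, taken over all
$a_1,\ldots,a_d\in\QQ^*$.

\begin{theorem}
\label{T:unit}
If $P$ is a fixed set of $\rho\ge2$ primes, then $A(d)=d^{(\rho+o(1))d}$ as
$d\to\infty$.
\end{theorem}

In Section~\ref{S:span} we derive the first two theorems from the third. The
upper bound in Theorem~\ref{T:unit} is proved by an induction that we set up in
Section~\ref{S:induction}. In Section~\ref{S:trees} we record the $p$-adic
cancellations in a solution by a tree, one for each $p\in P$, and we count the
possible trees. In Section~\ref{S:nearby} we show that once the trees and the
approximate valuations are known, the equation breaks into shorter ones.
Sections~\ref{S:scales} and~\ref{S:classes} show that, given the trees, there
are few choices for the approximate valuations. In Section~\ref{S:unit} we
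check that the saving from the shorter equations outweighs the number of
choices.

Krenn, Suppakitpaisarn, and Wagner~\cite{KSW} proved a lower bound of order
$\log n/\log\log n$ for representations whose summands are positive, or whose
exponents are assumed to be $O(\log n)$. For unrestricted representations,
Hajdu and Tijdeman~\cite{HT}, addressing a question of Nathanson, proved that
$S(r)<\exp(r^{C})$. They also state a bound which for two primes reads
$S(r)\le(2r)^{(2+\epsilon)r}$ for $r$ beyond a threshold~\cite[\S5]{HT}. That
threshold is allowed to depend on $r$, as it comes from the qualitative
Subspace Theorem with $r$ fixed, and the exponent is twice the true one. The
upper bound for $s(n)$ in Theorem~\ref{T:span} is not the new part: its proof
is a version of the recoding method of Avanzi, Dimitrov, Doche, and
Sica~\cite{ADDS}.

For fixed $P$, the best earlier upper bound for $A(d)$ that we know of is
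Evertse's~\cite{Ev},
\begin{equation}
\label{EQ:Evertse}
 A(d)\le(2^{35}d^2)^{d^3(\rho+1)},
\end{equation}
and we use it to start the induction. Our other main input is the interval
form of the Subspace Theorem due to Evertse and Ferretti~\cite{EF}. Our
determinant estimates are variants of the gap principles that are standard in
that subject; see~\cite[\S4]{EF}. The lower bound in Theorem~\ref{T:unit} is a
familiar pigeonhole argument; see~\cite{EMST} for lower bounds when $d$ is
fixed and $\rho$ grows.

\section{Proofs of Theorems~\ref{T:span} and~\ref{T:smallest}}
\label{S:span}

In this section we assume Theorem~\ref{T:unit} for $P=\{2,3\}$.

\begin{lemma}
\label{L:upper}
For all integers $n\ge2$ and $k\ge3$ we have $s(n)\le(\log_2n)/k+2^{k-1}+1$.
\end{lemma}

\begin{proof}
Every odd residue modulo $2^k$ has the form $\pm3^b$ with $0\le b<2^{k-2}$.
So from an integer of $2$-adic valuation $a$ we can subtract some $\pm2^a3^b$,
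with $b$ in this range, to get a multiple of $2^{a+k}$. Let
$m=\lceil\log_2n\rceil$. Starting from $n$, repeat this step until the
remainder has the form $2^mn'$. This takes at most $(m-1)/k+1$ steps. The
exponents $a$ used are distinct and less than $m$, so
$|n'|\le1+3^{2^{k-2}-1}<2^{2^{k-1}}$. Now write $|n'|$ in binary.
\end{proof}

\begin{lemma}
\label{L:tuples}
For every $\epsilon>0$ there is a $C$ with the following property. For $r\ge1$
and $N\ge3$, there are at most $(C(r+\log N))^{(2+\epsilon)r}$ ordered
$r$-tuples of $\{2,3\}$-integers that have sum in $[1,N]$ and have no vanishing
subsum.
\end{lemma}

\begin{proof}
Let $Y$ be a finite set of such tuples, let $m=\lceil(\log N)/r\rceil$, and let
$G=2^{mr+1}$. For $(y^{(1)},\ldots,y^{(m)})\in Y^m$ and
$\gamma\in\{1,\ldots,G\}^m$, consider the sum
\[
 \sum_{j=1}^m\sum_{i=1}^r\gamma_jy_i^{(j)}.
\]
Each nonempty subsum is a nonzero linear form in $\gamma$, so it vanishes for
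at most a fraction $1/G$ of all $\gamma$. Hence there is a $\gamma$ for which
at least half of the elements of $Y^m$ give no vanishing subsum. The full sum
is an integer in $[1,mGN]$, so
\[
 (\#Y)^m\le2mGN\,A(mr).
\]
Theorem~\ref{T:unit} gives $A(d)\le(C'd)^{(2+\epsilon)d}$ for all $d$, with
$C'$ depending on $\epsilon$. Take $m$th roots, and use $N^{1/m}\le e^r$ and
$mr\le r+\log N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:span}]
The upper bound for $s(n)$ follows from Lemma~\ref{L:upper} when $2^k$ is
within a factor $2$ of $\log n/(\log\log n)^2$. It implies that for large $N$
the set in the theorem contains every $n\le N^{\alpha-\epsilon}$.

A shortest representation has no vanishing subsum. Its summands are distinct,
since two equal summands could be combined. So an integer of span $r$ gives at
least $r!$ of the tuples in Lemma~\ref{L:tuples}. For
$r\le\alpha\log N/\log\log N$, the number of $n\le N$ of span $r$ is therefore
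at most $(2C\log N)^{(2+\epsilon)r}/r!$. This bound increases with $r$ in the
given range, and for the largest $r$ it is $N^{(1+\epsilon)\alpha+o(1)}$. Sum
over $r$ and let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:smallest}]
Since $s(n+1)\le s(n)+1$, the number $S(r)$ is the least positive $n$ with
$s(n)\ge r$. If $N=r^{\beta r}$ with $\beta>0$ fixed, then
$\log N/\log\log N\sim\beta r$. So for large $r$, Theorem~\ref{T:span} gives
$S(r)>N$ if $\beta<1$ and $S(r)\le N$ if $\beta>1$.
\end{proof}

\section{Subspaces and the induction}
\label{S:induction}

From now on $P$ is a fixed set of $\rho\ge2$ primes, and $v_p$ is the $p$-adic
valuation. For $x\in\QQ^r$ and $I\subseteq\{1,\ldots,r\}$ we write
\[
 x_I=\sum_{i\in I}x_i\qquad\text{and}\qquad x|_I=(x_i)_{i\in I}.
\]
The subspace generated by a set $Y$ is denoted $\langle Y\rangle$.

Given $c\in(\QQ^*)^r$, a \emph{point} is a vector $x$ with $x_i\in c_i\Gamma$
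for all $i$. Points are always counted up to scaling by $\Gamma$. A point $x$
of a subspace $V\subseteq\QQ^r$ is \emph{nondegenerate in $V$} if replacing
some but not all of its coordinates by $0$ never gives an element of $V$. It is
then also nondegenerate in every smaller subspace that contains it. Thus $A(d)$
is the largest number of nondegenerate points in the hyperplane
$x_1+\cdots+x_{d+1}=0$, as $c$ varies. Let $U(d)$ be the supremum of the number
of nondegenerate points in $V$, over all $r$, $c$, and $V$ with $\dim V\le d$.
We have $A(d)\le U(d)$ and $U(1)=1$.

\begin{lemma}
\label{L:subspace}
For $d\ge2$ we have
\[
 U(d)\le\max_{2\le i\le d}A(i)U(d+1-i)
 +\sum_{1\le i<d/2}\binom{d+1}{i+1}A(i)U(d-i).
\]
In particular, $U(d)$ is finite by~\eqref{EQ:Evertse}.
\end{lemma}

\begin{proof}
Suppose $2\le\dim V\le d$ and $V$ has a nondegenerate point. If two coordinates
are proportional on $V$, we can delete one of them without losing any
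nondegenerate points, so assume that no two are. Since $V\ne\QQ^r$, there is a
relation $\sum_{j\in I}\gamma_jx_j=0$ on $V$ with $I$ minimal, and
$3\le\#I\le d+1$.

If no proper subsum of this relation vanishes at the point $x$, put $i=\#I-1$.
There are at most $A(i)$ choices for $x|_I$ up to scaling, and each confines
$x$ to a subspace of dimension at most $d+1-i$. Otherwise let $B$ index a
shortest vanishing subsum and put $i=\#B-1$, so that $1\le i<d/2$. Given $B$,
there are at most $A(i)$ choices for $x|_B$ up to scaling. The coordinates in
$B$ are independent on $V$, so each choice confines $x$ to a subspace of
dimension at most $d-i$.
\end{proof}

Fix $\epsilon$ with $0<\epsilon<1$. For $\Theta\ge1$ put
\[
 \kappa=(1+\epsilon)\rho,\qquad F(d)=\Theta^{d-1}(d!)^{\kappa}.
\]

\begin{proposition}
\label{P:step}
There is a $d_0$, depending only on $P$ and $\epsilon$, such that if $d\ge d_0$
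and $U(i)\le F(i)$ for $1\le i<d$, then $A(d)\le F(d)/2$.
\end{proposition}

Until this is proved in Section~\ref{S:unit}, we assume that $U(i)\le F(i)$ for
$i<d$, we put $r=d+1$, and we fix $c$. A \emph{solution} is a nondegenerate
point of $x_1+\cdots+x_r=0$. We may assume that the $c_i$ are positive integers
with greatest common divisor $1$ and with no prime factor in $P$.

We will choose a number $\delta\in(0,1)$ in terms of $P$ and $\epsilon$ at the
end. Let $b$ be the least integer with $(1+\delta)^{-b}\le\delta^3$, and let
$\omega=\lceil b/\delta\rceil$. We always assume that $r$ is large in terms of
$P$ and $\delta$. Constants implied by $O$ depend only on $P$, and those
implied by $O_\delta$ depend only on $P$ and $\delta$. The symbol $o$ refers to
$r\to\infty$ with $P,\epsilon,\delta$ fixed, and is uniform in everything else,
including $c$ and $\Theta$.

\section{Cancellation trees}
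\label{S:trees}

A \emph{tree} is a family of nonempty subsets of $\{1,\ldots,r\}$, any two of
which are nested or disjoint, that contains the whole set (the \emph{root}) and
all singletons (the \emph{leaves}). The tree is \emph{trivial} if it has no
other members. A \emph{node} is a member that is not a leaf. Each member $B$
other than the root has a \emph{parent} $B^+$, the smallest member properly
containing it, and $B$ is a \emph{child} of $B^+$. If a node $J$ has $d_J+1$
children, then $\sum_Jd_J=d$. A \emph{part} of $J$ is a union of some but not
all of its children. A node is \emph{small} if it has at most $\omega$
elements, and \emph{large} otherwise.

Let $x$ be a solution, let $p\in P$, and let $\Delta$ be a positive integer.
A tree is a \emph{$\Delta$-tree for $x$ at $p$} if
\begin{equation}
\label{EQ:tree}
 v_p(x_J)\ge v_p(x_H)+\Delta
 \quad\text{for every node $J$ and every part $H$ of $J$.}
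\end{equation}
At the root this holds automatically, because there $x_J=0$. The \emph{level}
$\ell_p(J)$ of a node is the minimum of $v_p(x_B)$ over its children $B$.

\begin{lemma}
\label{L:maximal}
In a $\Delta$-tree that is maximal under inclusion, every part $H$ of a node
$J$ satisfies $\ell_p(J)\le v_p(x_H)\le\ell_p(J)+r(\Delta-1)$.
\end{lemma}

\begin{proof}
The first inequality is clear. Let $B$ be a child of $J$ with
$v_p(x_B)=\ell_p(J)$. By~\eqref{EQ:tree} we have
$v_p(x_H)=v_p(x_{J\setminus H})$, so we may assume $B\subseteq H$. Suppose
$H\ne B$. Adding $H$ to the tree preserves~\eqref{EQ:tree} at all the old
nodes, so the condition fails at $H$. That is, $H$ has a part $H'$ with
$v_p(x_{H'})\ge v_p(x_H)-(\Delta-1)$. The same inequality then holds for
$H\setminus H'$. Replace $H$ by whichever of these two sets contains $B$, and
repeat. We reach $B$ in fewer than $r$ steps.
\end{proof}

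A \emph{forest} is a tuple $\bT=(\cT_p)_{p\in P}$ of trees; it is trivial if
all its trees are. We now define a weight that will measure both how rare a
forest is and how much it shortens our equation.

Fix a cyclic permutation $p\mapsto p'$ of $P$. In each tree $\cT_p$ choose, by
some fixed rule, a node $J_p$ with the greatest number of children. A
\emph{twig} of $\cT_p$ is a small node that is a child of $J_p$. A twig of
$\cT_{p'}$ is \emph{useful} if it is contained in $J_p$ and contains a leaf
that is a child of $J_p$. Let $t_p$ be the number of useful twigs of
$\cT_{p'}$. For each of them, draw a \emph{link} from such a leaf to another
child of $J_p$ that meets the twig. The twigs are disjoint, so this leaf lies
on no other link. Hence the links form no cycle, and $t_p\le d_{J_p}$. The
\emph{weight} of $\bT$ is
\[
 w(\bT)=\sum_{p\in P}w_p,\qquad
 w_p=\log\frac{d!}{(d_{J_p}-t_p)!\,\prod_{J\ne J_p}d_J!},
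\]
where the product is over nodes of $\cT_p$. Note that
\begin{equation}
\label{EQ:multinomial}
 \frac{d!}{\prod_Jd_J!}\le e^{w_p}\le d!,
\end{equation}
so a nontrivial forest has weight at least $\log d$. We say that two indices
lie in the same \emph{cluster} of $\bT$ if their leaves have the same parent in
every $\cT_p$.

\begin{lemma}
\label{L:size}
Suppose $E\ge\log d$ and $w(\bT)\le E$. Then $\bT$ has $O(E/\log r)$ nodes and
$O(E/\log r)$ clusters. If one of its trees has $n$ pairwise disjoint large
nodes, then $n\le1+O(E/(\omega\log r))$.
\end{lemma}

\begin{proof}
If $N=N_1+\cdots+N_n$ with every $N_i\ge u\ge1$, then
\begin{equation}
\label{EQ:parts}
 \frac{N!}{N_1!\cdots N_n!}\ge\Bigl(\frac N{eu}\Bigr)^{u(n-1)}.
\end{equation}
Indeed, the left side is least when all but one of the $N_i$ equal $u$, and
$N!/(N-i)!\ge(N/e)^i$. With $u=1$, this and~\eqref{EQ:multinomial} bound the
number of nodes. The sum of $d_J$ over the nodes contained in a large node is
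at least $\omega$. So grouping the $d_J$ and taking $u=\omega$ gives the last
assertion.

Let $s_J$ be the number of children of $J$ that are leaves. If $\cT_p$ has $L$
nodes, then $r!/\prod s_J!\le r^{L+1}d!/\prod d_J!=e^{O(E)}$. The left side is
the size of the orbit, under permutations of the indices, of the map sending a
leaf to its parent. The orbit of the tuple of these $\rho$ maps therefore has
size $e^{O(E)}$. This size is $r!/\prod_\alpha(\#\alpha)!$, where $\alpha$ runs
over the clusters. Apply~\eqref{EQ:parts} again.
\end{proof}

\begin{lemma}
\label{L:forests}
For $E\ge\log d$, there are at most $e^{(1+O(\delta))E}$ forests of weight at
most $E$.
\end{lemma}

\begin{proof}
The number of rooted trees on $N$ labelled vertices in which vertex $i$ has
$q_i$ children is $(N-1)!/\prod q_i!$ when $\sum q_i=N-1$
\cite[\S5.3]{St}. Label the nodes in all possible ways and use
$\sum_{q=2}^n1/q\le\log n$. We find that the trees with $n$ given leaves and
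$L$ nodes satisfy
\begin{equation}
\label{EQ:Prufer}
 \sum_{\cT}\prod_Jd_J!\le(n-1)!\binom{n-1+L}{L}(\log n)^L.
\end{equation}
It suffices to show that $\sum e^{-w(\bT)}\le e^{O(\delta E)}$, where the sum is
over the nontrivial forests of weight at most $E$.

Suppose first that $E\ge r^{1-\delta}$. By Lemma~\ref{L:size}, each tree has at
most $k$ nodes, for some $k$ of order $E/\log r$. By~\eqref{EQ:multinomial}
and~\eqref{EQ:Prufer}, the sum is at most the $\rho$th power of
$k\binom{d+k}k(\log r)^k$. This is $e^{O(\delta E)}$, because
$d/k=O(r^\delta\log r)$.

Now suppose $E<r^{1-\delta}$. Put $m_p=d-d_{J_p}$ and $m=\sum_p(m_p+t_p)$.
Since $d_{J_p}$ is the largest of the $d_J$, inequality~\eqref{EQ:multinomial}
gives $e^{w_p}\ge2^{m_p}$. Also $t_p\le m_{p'}$, so $m\le3E$. Therefore
\begin{equation}
\label{EQ:wp}
 e^{-w_p}\le(2/r)^{m_p+t_p}\prod_{J\ne J_p}d_J!.
\end{equation}
The product is at most $m^{m_p}$, so
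\begin{equation}
\label{EQ:m}
 m\log(r/2m)\le E\qquad\text{and}\qquad m=O_\delta(E/\log r).
\end{equation}

Let $I_p$ be the set of indices whose leaves are not children of $J_p$. Let $I$
be the union of the $I_p$, and let $u=\#I$. We claim that
\begin{equation}
\label{EQ:union}
 u\le(1+\delta)m.
\end{equation}
The size of $I_p$ is $m_p$ plus the number of children of $J_p$ that are nodes.
At most $m_p/\omega\le\delta m_p$ of these are large, and the others are twigs.
So $\sum\#I_p\le(1+\delta)m+z$, where $z$ is the total number of twigs that are
not useful. Let $Z$ be the set of pairs $(i,p)$ such that $i$ lies in $I_p$ and
in at least one other $I_q$. Then $u\le\sum\#I_p-\#Z/2$, so it is enough to
show that $\#Z\ge2z$.

Let $B$ be a twig of $\cT_{p'}$ that is not useful; note that
$B\subseteq I_{p'}$. If $B$ has an element $i\notin J_p$, assign to $B$ the
pairs $(i,p')$ and $(i,p)$. Otherwise $B\subseteq I_p$, and we assign to $B$
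two pairs $(i,p')$ with $i\in B$. All these pairs lie in $Z$. An assigned pair
$(i,q)$ determines $B$: it is the twig containing $i$ in $\cT_q$ if $i\in J_q$,
and in $\cT_{q'}$ if $i\notin J_q$. This proves~\eqref{EQ:union}.

Fix the numbers $u$, $m_p$, $t_p$, and the number of nodes of each tree. There
are $E^{O(1)}$ ways to do so, and then at most
$\binom ru\le(er/m)^{(1+\delta)m}$ choices for $I$. Given $I$, delete all but
two fixed indices outside $I$. This turns $\cT_p$ into a tree with $u+2$ leaves
and at most $m+1$ nodes, from which $\cT_p$ can be recovered, and it changes
$d_{J_p}$ to $u+1-m_p$. So~\eqref{EQ:Prufer} gives
\[
 \sum_{\cT_p}\prod_{J\ne J_p}d_J!\le(u+1)^{m_p}(\log r)^{O(m)}.
\]
By~\eqref{EQ:wp}, the forests with the given numbers contribute at most
\[
 (2/r)^m(er/m)^{(1+\delta)m}(3m)^m(\log r)^{O(m)}
 \le(r/m)^{\delta m}(\log r)^{O(m)}
\]
to our sum. By~\eqref{EQ:m} this is $e^{O(\delta E)}$.
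\end{proof}

\section{Solutions with nearby valuations}
\label{S:nearby}

Lattices and lengths are taken over the local ring $\ZZ_{(p)}$.

\begin{lemma}
\label{L:det}
Let $z,z^{(1)},\ldots,z^{(m)}\in(\QQ^*)^n$, with all ratios $z^{(s)}_i/z_i$ in
$\Gamma$, and suppose the $z^{(s)}$ form a basis of a subspace $W$. Let
$p\in P$, and let $\mathcal F$ be a finite set of linear forms that contains
the coordinates and has no member vanishing at $z$. Suppose $D_1,\ldots,D_m$
are integers such that
\[
 |v_q(z^{(s)}_i/z_i)|\le D_s\qquad\text{and}\qquad
 v_p(f(z^{(s)}))\ge v_p(f(z))-D_s
\]
for all $s$, $i$, $q\in P$, and $f\in\mathcal F$. For
$\mathcal G\subseteq\mathcal F$ put
\[
 N(\mathcal G)=\{u\in W: v_p(f(u))\ge v_p(f(z))\text{ for all }f\in\mathcal G\}.
\]
Let $\mathcal I$ be a set of $m$ coordinates that are independent on $W$. Then
\[
 \tau:=\len N(\mathcal I)/N(\mathcal F)=O(D_1+\cdots+D_m+m\log m).
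\]
Moreover, if $f\in\mathcal F$ and $f(u)=\sum_{i\in\mathcal I}\gamma_iu_i$ on
$W$, then $v_p(\gamma_iz_i)\ge v_p(f(z))-\tau$ for every $i\in\mathcal I$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the product of the primes in $P$. The map
$u\mapsto(u_i/z_i)_{i\in\mathcal I}$ identifies $N(\mathcal I)$ with
$\ZZ_{(p)}^m$. The vector $\Pi^{D_s}z^{(s)}$ lies in $N(\mathcal F)$, and its
image has integer entries of absolute value at most $\Pi^{2D_s}$. The
determinant of these $m$ images is a nonzero integer of absolute value at most
$m!\,\Pi^{2\sum D_s}$, and $\tau$ is at most its valuation. For the last
assertion, apply the inclusion $p^\tau N(\mathcal I)\subseteq N(\mathcal F)$ to
the standard basis of $\ZZ_{(p)}^m$.
\end{proof}

Suppose we have fixed representative vectors for some solutions. The
\emph{distance along $\bT$} between two of them, $x$ and $x'$, is the maximum
of $|v_p(x_B)-v_p(x'_B)|$ over all $p\in P$ and all $B\in\cT_p$ other than the
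root.

\begin{lemma}
\label{L:solve}
Let $\bT$ be a nontrivial forest, and let $Y$ be a set of solutions such that
$\cT_p$ is a $\Delta$-tree for $x$ at $p$ for all $x\in Y$ and $p\in P$.
Suppose that $\Delta\ge r^3$, and that all distances in $Y$ along $\bT$ are at
most $2\Delta/r^2$. Then
\[
 \#Y\le F(d)\,e^{-(1+\epsilon-o(1))w(\bT)}.
\]
\end{lemma}

\begin{proof}
Let $J$ be a node of $\cT_p$ with children $B_1,\ldots,B_n$. Let $Y'$ be a
subset of $Y$ on which each $x|_{B_s}$ is fixed up to scaling. On $Y'$, the sum
$z_s=x_{B_s}$ is a fixed nonzero multiple of one coordinate of $x$, and
$z=(z_1,\ldots,z_n)$ determines $x|_J$. We claim that these vectors $z$ all
satisfy one homogeneous linear equation, with no vanishing proper subsum.

If $J$ is the root, we take $\sum z_s=0$. Otherwise let $W$ be the space
generated by the vectors $z$, and choose coordinates $\mathcal I$ forming a
basis of its dual. On $W$ write $\sum z_s=\sum\gamma_sz_s$, with $\gamma_s=0$
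for $s\notin\mathcal I$. Lemma~\ref{L:det} applies with any of the vectors $z$
as base point, and gives $\tau=O(\Delta/r+r\log r)<\Delta$. Hence
\[
 v_p(\gamma_sz_s)>v_p(x_J)-\Delta\ge v_p(x_H)
\]
for all $x\in Y'$, all $s$, and all parts $H$ of $J$. So no proper subsum of
$\sum(1-\gamma_s)z_s=0$ vanishes, and the claim follows. In particular, on $Y'$
there are at most $A(d_J)$ possibilities for $x|_J$ up to scaling.

Now choose $p$ with $w_p\ge w(\bT)/\rho$. Working upward from the leaves, first
determine $x|_J$ up to scaling for every small node $J$ of $\cT_{p'}$. There
are at most $U(\omega)$ choices at each node, so $e^{o(w(\bT))}$ in all by
Lemma~\ref{L:size}. Then do the same for every node of $\cT_p$. At $J_p$, each
link joins two children whose sums are in a known ratio. Combining linked terms
leaves an equation with $d_{J_p}+1-t_p$ terms and no vanishing proper subsum.
So at $J_p$ there are at most $A(d_{J_p}-t_p)$ choices, where we set $A(0)=1$.
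Since $w_p>0$, the numbers $d_{J_p}-t_p$ and $d_J$ for $J\ne J_p$ are all less
than $d$. By the induction hypothesis, the number of choices for $\cT_p$ is at
most
\[
 \Theta^{d-1}\Bigl((d_{J_p}-t_p)!\prod_{J\ne J_p}d_J!\Bigr)^\kappa
 =F(d)e^{-\kappa w_p}\le F(d)e^{-(1+\epsilon)w(\bT)}.\qedhere
\]
\end{proof}

\section{Scales and types}
\label{S:scales}

Let $h=\log\max c_i$, and let $M(x)$ be the maximum of $v_p(x_i/x_{i'})$ over
all $p\in P$ and all $i,i'$. Call a solution \emph{exceptional} if
$M(x)\le h/r^2$.

\begin{lemma}
\label{L:exceptional}
There are $o(F(d))$ exceptional solutions.
\end{lemma}

\begin{proof}
If $h<r^2$, they have $M(x)=0$, and there are at most $2^r$ of them. If
$h\ge r^2$, scale them so that the $y_i=x_i/c_i$ are integers with
$\log|y_i|=O(h/r^2)$. The primitive vector $c$ is orthogonal to all these
vectors $y$. If $d$ of them were independent, Cramer's rule would give
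$h\le\log d!+O(h/r)$, which is false. So there are at most $U(d-1)\le F(d-1)$
exceptional solutions.
\end{proof}

From now on we consider only solutions that are not exceptional. Put $R=r^4$.
The \emph{scale} of $x$ is the least integer $a\ge0$ such that $x$ has no
nontrivial $R^a$-tree at any $p\in P$. Lemma~\ref{L:maximal} gives
$M(x)\le r(R^a-1)$, so $a\ge1$. Put
\[
 \Delta_i=\max(1,R^{a-i}).
\]
Let $\bT_0$ be the trivial forest. For $i\ge1$, obtain $\bT_i$ by extending
each tree of $\bT_{i-1}$ to a maximal $\Delta_i$-tree for $x$ at the
corresponding prime; we fix one such choice for each $x$. Then $\bT_1$ is
nontrivial. Weights are bounded, so there is a least $j\ge1$ with
$w(\bT_{j+1})\le(1+\delta)w(\bT_j)$. Put
\[
 E=\begin{cases}
 \lceil w(\bT_j)\rceil&\text{if }\Delta_{j+1}>1,\\
 \lceil\rho\log d!\rceil&\text{if }\Delta_{j+1}=1.
 \end{cases}
\]
In both cases $E\ge\log d$ and
\begin{equation}
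\label{EQ:growth}
 w(\bT_i)\le(1+\delta)^{i-j}E\qquad(1\le i\le j+1).
\end{equation}
We call $(a,j,\bT_1,\ldots,\bT_{j+1})$ the \emph{type} of $x$, and $E$ the
\emph{size} of the type.

To count scales we use the following case of~\cite[Thm.~1.2]{EF}. We have
combined it with the description, given just after that theorem, of the
exceptional subspace by vanishing subsums.

\begin{theorem}[Evertse and Ferretti]
\label{T:EF}
Let $n\ge2$ and $D\ge1$. For each $u\in P\cup\{\infty\}$, let
$L_{1u},\ldots,L_{nu}$ be independent forms chosen from $Z_1,\ldots,Z_n$ and
$Z_1+\cdots+Z_n$. Let $\mu_{iu}$ be reals with $\sum_i\mu_{iu}=0$ for each $u$
and $\sum_u\max_i\mu_{iu}\le1$. Consider the reals $Q\ge n^D$ for which
\[
 \prod_u\max_i|L_{iu}(z)|_uQ^{-\mu_{iu}}\le Q^{-1/D}
\]
holds for some $z\in\QQ^n$ that is integral at all primes outside $P$ and has
no vanishing nonempty subsum. These $Q$ lie in a union of at most
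$10^54^nn^{10}D^2\log(6nD)$ intervals of the form $[Q_0,Q_0^{D\log6n})$.
\end{theorem}

\begin{lemma}
\label{L:scales}
Let $E\ge\log d$, and let $\bT$ be a forest of weight at most $2E$. The
solutions with $\bT_2=\bT$ have at most $e^{o(E)}$ different scales.
\end{lemma}

\begin{proof}
We have $h<r^2M(x)\le r^3R^a$, so only $O(1)$ scales satisfy
$R^{a-2}<\max(1,h)$. Assume then that $\Delta_2=R^{a-2}\ge\max(1,h)$. Let $k$
be the number of nodes of $\bT$ plus the number of its clusters, so that
$k=O(E/\log r)$ and $k=O(r)$. Scale $x$ so that every root has level $0$.

Each node $J$ is a union of clusters, say $n(J)$ of them. Let $\theta$ be the
maximum of
\[
 \frac{v_p(x_J)-\min_{i\in J}v_p(x_i)}{n(J)}
\]
over all $p$ and all nodes $J$ of $\cT_p$ other than the root. Since $\bT_1$ is
nontrivial, and by Lemma~\ref{L:maximal} for $\bT_0$, we have
\begin{equation}
\label{EQ:theta}
 r^3\Delta_2=R^{a-1}/r\le\theta\le rR^a.
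\end{equation}

We first show that there are few possibilities for the levels, to precision
comparable with $\theta$. For a node $J$ of $\cT_p$ other than the root, put
$g(J)=\ell_p(J^+)-\ell_p(J)$. If $J$ has children that are nodes, join it to
one such child $B$ with $n(B)$ as large as possible. This divides the nodes
other than the root into chains. The sum of $g$ along a chain with top $J$
telescopes, and is at most $\theta n(J)$. Also $n(J^+)\ge2n(J)$ for such a top,
unless $J^+$ is the root. So each cluster lies in at most $1+\log_2k$ tops, and
$\sum g(J)\le\theta k(1+\log_2k)$. Lemma~\ref{L:maximal} gives
$g(J)\ge-r\Delta_2\ge-\theta$, so $\sum|g(J)|=O(\theta k\log k)$.

Put $C=(2+\sum_{p\in P}\log p)/\log2$ and $\eta=\theta/C$, and let
$m_p(J)=\lfloor\ell_p(J)/\eta\rfloor$. These integers vanish at the roots, and
$\sum|m_p(J^+)-m_p(J)|=O(k\log k)$. So there are at most
$(O(\log k))^k=e^{o(E)}$ possibilities for them. Fix them. Fix also a prime $q$
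and a node $J\in\cT_q$ at which $\theta$ is attained, and a cluster
$\alpha_0\subseteq J$ on which $\min_{i\in J}v_q(x_i)$ is attained. There are
at most $k^2$ choices for these.

Let $n=n(J)$, and let $z$ be the vector of the sums $x_\alpha$ over the
clusters $\alpha\subseteq J$. It has no vanishing subsum, because $J$ is not
the root. Let $\alpha^p$ be the common parent in $\cT_p$ of the leaves in
$\alpha$. By Lemma~\ref{L:maximal}, $x_\alpha$ is the product of
$\prod_pp^{\ell_p(\alpha^p)}$ and an integer of absolute value at most
$re^{h+O(r\Delta_2)}\le e^\eta$. Thus the forms $L_{\alpha u}=Z_\alpha$ satisfy
\begin{equation}
\label{EQ:forms}
 \log|L_{\alpha u}(z)|_u\le\eta\,\xi_{\alpha u},
\end{equation}
where
\[
 \xi_{\alpha p}=-m_p(\alpha^p)\log p,\qquad
 \xi_{\alpha\infty}=1+\sum_{p\in P}(m_p(\alpha^p)+1)\log p.
\]
We have $v_q(x_J)\ge\ell_q(\alpha_0^q)+n\theta$. So~\eqref{EQ:forms} remains
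true when we replace $L_{\alpha_0q}$ by $\sum Z_\alpha$ and decrease
$\xi_{\alpha_0q}$ by $nC\log q$. After this change
$\sum_{\alpha,u}\xi_{\alpha u}\le-n$. In particular $n\ge2$, by the product
formula.

Let $\bar\xi_u$ be the average of $\xi_{\alpha u}$ over $\alpha$. Since
$\xi_{\alpha u}=O(k\log k)$, there is a $D=O(k\log k)$ such that the numbers
$\mu_{\alpha u}=(\xi_{\alpha u}-\bar\xi_u)/D$ satisfy the hypotheses of
Theorem~\ref{T:EF}. They depend only on the choices we have fixed. For
$Q=e^{D\eta}\ge n^D$, the product in that theorem is at most
$\exp(\eta\sum_u\bar\xi_u)\le Q^{-1/D}$. Therefore $\theta$ lies in one of
$e^{O(k)}$ intervals, each with endpoints in ratio $D\log6n\le R$.
By~\eqref{EQ:theta}, each interval allows $O(1)$ scales.
\end{proof}

\begin{lemma}
\label{L:types}
There are at most $e^{(1+O(\delta))E}$ types of size $E$.
\end{lemma}

\begin{proof}
We use~\eqref{EQ:growth} throughout. It gives $j=O_\delta(\log E)$.
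Lemma~\ref{L:forests} gives $e^{(1+O(\delta))E}$ choices for $\bT_{j+1}$. Each
$\bT_{i-1}$ is obtained by deleting nodes from $\bT_i$. By Lemma~\ref{L:size},
the forests $\bT_1,\ldots,\bT_{j+1}$ have $O_\delta(E/\log r)$ nodes in total,
so there are $e^{o(E)}$ choices for the earlier forests. Lemma~\ref{L:scales}
gives $e^{o(E)}$ choices for $a$.
\end{proof}

\section{Solutions of a given type}
\label{S:classes}

Fix a type of size $E$, and put $\bT=\bT_{j+1}$ and $\Delta=\Delta_{j+1}$.
Nodes, levels, and distances now refer to $\bT$. In each $\cT_p$ list the large
nodes as $K_1,K_2,\ldots$ in order of size. Represent each solution of the
given type by the vector with $x_1>0$ and $\ell_p(K_1)=0$ for every $p$.

Let $T\ge r(\Delta-1)$ be a positive integer. Two solutions of our type are in
the same \emph{$T$-class} if they have the same value of
$\lfloor\ell_p(J)/T\rfloor$ for every $p$ and every node $J$ of $\cT_p$. By
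Lemma~\ref{L:maximal}, every $B\in\cT_p$ other than the root satisfies
\begin{equation}
\label{EQ:round}
 0\le v_p(x_B)-T\lfloor\ell_p(B^+)/T\rfloor\le2T.
\end{equation}
So distances within a $T$-class are at most $2T$. We begin with a crude count.

\begin{lemma}
\label{L:crude}
There are at most $e^{O_\delta(E)}$ $T$-classes. If $T\ge R^b\Delta$, there are
at most $e^{O(\delta E)}$.
\end{lemma}

\begin{proof}
Suppose $T\ge R^\beta\Delta$, where $\beta$ is $0$ or $b$. Let $J$ be a node of
$\cT_p$ that is in $\bT_i$ but not in $\bT_{i-1}$. The children of $J$ and of
$J^+$ are all parts of one node of $\bT_{i-1}$. So Lemma~\ref{L:maximal} gives
\[
 |\ell_p(J^+)-\ell_p(J)|\le r\Delta_{i-1}\le R^{j+3-i-\beta}T.
\]
Thus $\lfloor\ell_p(J^+)/T\rfloor-\lfloor\ell_p(J)/T\rfloor$ takes at most
$5R^{\max(0,j+3-i-\beta)}$ values. These differences determine the class. By
Lemma~\ref{L:size} and~\eqref{EQ:growth}, the logarithm of the number of
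classes is at most
\[
 o(E)+O(E)\sum_{s\ge0}s(1+\delta)^{3-\beta-s}
 =o(E)+O\bigl(\delta^{-2}(1+\delta)^{-\beta}E\bigr).\qedhere
\]
\end{proof}

Let $k=\lceil C_1E/\log r\rceil$, where $C_1$ is a large constant depending on
$P$ and $\delta$. We take $C_1$ large enough that $\bT$ has at most $k$ nodes,
and that $k\ge r$ if $\Delta=1$. Call a solution \emph{good} if its
$r\Delta$-class generates a space of dimension at least $d-k$. Any other
$r\Delta$-class has at most $F(d-k)\le F(d)(d/e)^{-k}$ elements. So by
Lemma~\ref{L:crude} we can choose $C_1$ such that
\begin{equation}
\label{EQ:bad}
 \text{at most $F(d)e^{-2E}$ solutions of our type are not good.}
\end{equation}
Call a class \emph{good} if it contains a good solution. Put
\[
 \lambda=\lfloor\sqrt{\log r}\rfloor,\qquad
 T_0=\begin{cases}r^2\Delta&\text{if }\Delta>1,\\
 \lceil\log r\rceil&\text{if }\Delta=1.\end{cases}
\]

Let $T$ be a multiple of $T_0$, and let $x$ be a good solution with $T$-class
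$Y'$. Then $\langle Y'\rangle$ has a basis in $Y'$ whose distances $D_s$ from
$x$ satisfy
\begin{equation}
\label{EQ:basis}
 \sum_sD_s+r\log r=O(kT).
\end{equation}
If $\Delta=1$, this holds because $k\ge r$. If $\Delta>1$, we take all but at
most $k$ of the basis vectors from the $r\Delta$-class of $x$, which gives
$\sum D_s\le2kT+2r^2\Delta$.

For a class $Y$ define
\[
 \Phi(Y)=\dim\langle Y\rangle+\sum_B\dim\langle Y|_B\rangle,
\]
where $B$ runs over the maximal small nodes of all the trees. No term increases
when we pass to a subclass. If $T$ is a multiple of $T_0$ and $Y$ is a good
$T$-class, then $d-k\le\Phi(Y)\le d+\omega k$.

A $\lambda T$-class obviously contains at most $\lambda^k$ $T$-classes. The
next lemma improves on this when $\Phi$ does not fall much. Let $n_0$ be the
number of large nodes, other than the nodes $K_1$, that have no large child.
Lemma~\ref{L:size} gives $n_0=O(E/(\omega\log r))$.

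\begin{lemma}
\label{L:refine}
Let $T$ be a multiple of $T_0$, let $Y$ be a $\lambda T$-class, and let
$\phi\ge0$. The number of good $T$-classes $Y'\subseteq Y$ with
$\Phi(Y')=\Phi(Y)-\phi$ is at most
$\lambda^{n_0}\exp(O_\delta(k+\lambda\phi))$.
\end{lemma}

\begin{proof}
We treat one prime $p$ at a time, and drop it from the notation. For a node $J$
let $m(J)$ be the value of $\lambda T\lfloor\ell(J)/\lambda T\rfloor$ on $Y$,
and let $m'(J)$ be the value of $T\lfloor\ell(J)/T\rfloor$ on $Y'$. Then
$0\le m'-m<\lambda T$, and we must count the possible functions $m'$. Let
\emph{group $s$} consist of $K_s$ and the small nodes whose smallest large
ancestor is $K_s$.

\emph{Step 1: differences within a group.}
Call a maximal small node $B$ \emph{stable} for $Y'$ if
$\langle Y'|_B\rangle=\langle Y|_B\rangle$. At most $\phi$ of them are
unstable. There are at most $2^k$ choices for which ones these are. For each
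unstable $B$ there are at most $(2\lambda)^\omega$ possibilities for the
numbers
\begin{equation}
\label{EQ:differences}
 m'(J)-m'(B^+),\qquad J\subseteq B\text{ a node}.
\end{equation}

Suppose instead that $B$ is stable for two $T$-classes $Y'$ and $Y''$ in $Y$.
Take $x'\in Y'$ and $x''\in Y''$, and put $\zeta(J)=v(x''_J)-v(x'_J)$. For a
node $J\subseteq B$ we have $x''|_J\in\langle Y'|_J\rangle$. Apply the last
assertion of Lemma~\ref{L:det} to this space, with base point $x'|_J$ and with
$f$ the sum of the coordinates. Then do the same with $Y'$ and $Y''$ exchanged.
We get
\[
 \min_{i\in J}\zeta(\{i\})-O_\delta(T)\le\zeta(J)
 \le\max_{i\in J}\zeta(\{i\})+O_\delta(T).
\]
By~\eqref{EQ:round}, the values of $\zeta$ on two children of one node differ
by $O(T)$. By induction upward from the leaves, $\zeta$ varies by $O_\delta(T)$
over all members of the tree contained in $B$. So~\eqref{EQ:round} shows that
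the numbers~\eqref{EQ:differences} for $Y'$ and $Y''$ differ by $O_\delta(T)$.
They are multiples of $T$, so they have $O_\delta(1)$ possibilities when $B$ is
stable.

Hence there are $\exp(O_\delta(k+\phi\log\lambda))$ possibilities for the
differences of $m'$ within groups. Fix them. It remains to determine the
numbers $m'(K_s)$. We have $m'(K_1)=0$. At the other large nodes with no large
child we allow all $\lambda$ values, which accounts for the factor
$\lambda^{n_0}$. For each remaining $K_s$, fix a large child $B_s$. Sums over
$s$ below run over these remaining indices.

\emph{Step 2: predicting the remaining levels.}
Let $V=\langle Y\rangle$ and $W=\langle Y'\rangle$, so that
$\dim V/W\le\phi$. Let $x\in Y'$ be good. For $s\ge0$, let $\Lambda_s$ be the
lattice of all $u\in V$ such that, for every member $B$ of the tree other than
the root,
\[
 v(u_B)\ge\begin{cases}
 m'(B^+)&\text{if $B^+$ is in one of the first $s$ groups,}\\
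 m(B^+)&\text{otherwise.}\end{cases}
\]
These lattices decrease with $s$, and they all contain $x$ and
$p^{\lambda T}\Lambda_0$. Put
\[
 \pi_s=\min\{v(u_{B_s}):u\in\Lambda_{s-1}\},\qquad\sigma_s=m'(K_s)-\pi_s.
\]
Since $x\in\Lambda_{s-1}$, inequality~\eqref{EQ:round} gives $\sigma_s\ge-2T$.
We will show that
\begin{equation}
\label{EQ:errors}
 \sum_s\max(\sigma_s,0)\le\lambda T\phi+O(kT).
\end{equation}
It follows that the integers $\lfloor\sigma_s/T\rfloor+2$, which are
nonnegative and at most $k$ in number, have at most $2^{\lambda\phi+O(k)}$
possibilities. Now $\pi_s$ depends only on $Y$ and on the values of $m'$ on the
first $s-1$ groups, and $m'(K_s)$ is a multiple of $T$. So these integers
determine the $m'(K_s)$ in turn, and the lemma follows.

\emph{Step 3: proof of~\eqref{EQ:errors}.}
Let $\Lambda'_s=\{u\in\Lambda_{s-1}:v(u_{B_s})\ge m'(K_s)\}$. Then
$\Lambda_s\subseteq\Lambda'_s\subseteq\Lambda_{s-1}$. Writing a bar for images
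in $V/W$, we have
\[
 \max(\sigma_s,0)=\len\frac{\Lambda_{s-1}}{\Lambda'_s}
 =\len\frac{\overline{\Lambda_{s-1}}}{\overline{\Lambda'_s}}
 +\len\frac{\Lambda_{s-1}\cap W}{\Lambda'_s\cap W}.
\]
The first terms on the right add up to at most the length of
$\overline{\Lambda_0}/p^{\lambda T}\overline{\Lambda_0}$, which is at most
$\lambda T\phi$.

For the second terms, list the members $B$ of the tree other than the root
according to the group of $B^+$. Within group $s$, put $B_s$ first if it is
defined, and put the others in order of size. Let $f_1,f_2,\ldots$ be the
corresponding forms $u\mapsto u_B$. Let $\mathcal I$ consist of those that are
not linear combinations, on $W$, of earlier forms. Then $\mathcal I$ is a basis
of the dual of $W$. Every node is listed after its children, so $\mathcal I$
consists of coordinates. In the notation of Lemma~\ref{L:det}, with base point
$x$, put
\[
 N_i=N(\mathcal I\cup\{f_1,\ldots,f_i\}),\qquad\tau_i=\len N_{i-1}/N_i.
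\]
That lemma and~\eqref{EQ:basis} give $\sum\tau_i=O(kT)$.

Suppose $f_i$ corresponds to $B_s$, and let $u\in\Lambda_{s-1}\cap W$. The
forms before $f_i$ come from the first $s-1$ groups, so~\eqref{EQ:round} gives
$v(f_l(p^{2T}u))\ge v(f_l(x))$ for $l<i$. Let $u'\in W$ agree with $p^{2T}u$ on
the forms of $\mathcal I$ that come before $f_i$, and vanish on the other forms
of $\mathcal I$. Since $f_i\notin\mathcal I$, we have
$f_l(u')=f_l(p^{2T}u)$ for all $l\le i$. Thus $u'\in N_{i-1}$ and
$p^{\tau_i}u'\in N_i$, so
\[
 v(u_{B_s})+2T+\tau_i\ge v(x_{B_s})\ge m'(K_s).
\]
The length of $(\Lambda_{s-1}\cap W)/(\Lambda'_s\cap W)$ is therefore at most
$2T+\tau_i$. These bounds add up to $O(kT)$, which proves~\eqref{EQ:errors}.
\end{proof}

\begin{lemma}
\label{L:onetype}
A type of size $E$ has at most $F(d)e^{-(1+\epsilon-O(\delta))E}$ solutions.
\end{lemma}

\begin{proof}
Let $t$ be the least integer with $\lambda^t\ge R^b$. Then $t=o(\log r)$ and
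$\lambda^t\le R^{2b}$. By Lemma~\ref{L:crude}, there are at most
$e^{O(\delta E)}$ $\lambda^tT_0$-classes. Every good $T_0$-class is reached
from one of these by $t$ refinements through good classes, during which $\Phi$
falls by at most $(\omega+1)k$ in total. There are at most $2^{t+(\omega+1)k}$
possibilities for the sequence of falls. By Lemma~\ref{L:refine}, the number of
good $T_0$-classes is at most
\[
 e^{O(\delta E)}R^{2bn_0}\exp\bigl(O_\delta(kt+k\lambda)\bigr).
\]
Here $kt+k\lambda=o(E)$ and $bn_0\log R=O(bE/\omega)=O(\delta E)$. So there are
at most $e^{O(\delta E)}$ good $T_0$-classes.

We claim that each $T_0$-class has at most $F(d)e^{-(1+\epsilon-o(1))E}$
elements. If $\Delta>1$, then $\Delta_j=r^4\Delta$, and distances in the class
are at most $2T_0=2\Delta_j/r^2$. The claim is then Lemma~\ref{L:solve},
applied to $\bT_j$ and $\Delta_j$. If $\Delta=1$, each $v_p(x_i)$ equals the
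level of its parent, so the class has at most $2^rT_0^{\rho r}=e^{o(E)}$
elements. The claim then holds because $F(d)\ge e^{(1+\epsilon)(E-1)}$.
Together with~\eqref{EQ:bad}, this proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{T:unit}}
\label{S:unit}

\begin{proof}[Proof of Proposition~\ref{P:step}]
By Lemmas~\ref{L:exceptional}, \ref{L:types}, and~\ref{L:onetype}, the number
of solutions is at most
\[
 o(F(d))+F(d)\sum_{E\ge\log d}e^{-(\epsilon-O(\delta))E},
\]
where $E$ runs over integers. The constant implied by $O$ depends only on $P$,
so we can choose $\delta$ to make the term $O(\delta)$ at most $\epsilon/2$.
The total is then $o(F(d))$, uniformly in $c$ and $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:unit}]
Suppose $d\ge d_0$ and $U(i)\le F(i)$ for $i<d$. For $2\le i<d$ we have
$F(i)F(d+1-i)\le(2/d)^\kappa F(d)$. For $1\le i<d/2$ we have
$\binom{d+1}{i+1}\le\binom di^2$ and $F(i)F(d-i)\le\binom di^{-\kappa}F(d)$.
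So Lemma~\ref{L:subspace} and Proposition~\ref{P:step} give
\[
 \frac{U(d)}{F(d)}\le\max\Bigl(\frac12,\Bigl(\frac2d\Bigr)^\kappa\Bigr)
 +\sum_{1\le i<d/2}\binom di^{2-\kappa}.
\]
Since $\kappa>2$ and $\binom di\ge\max(d,2^i)$, the sum tends to $0$. Hence
$U(d)\le F(d)$ as soon as $d$ exceeds some $d_1$ that does not depend on
$\Theta$. The numbers $U(d)$ are finite and $U(1)=1$, so we can choose $\Theta$
with $U(d)\le F(d)$ for $d\le d_1$. By induction,
\[
 A(d)\le U(d)\le\Theta^{d-1}(d!)^{(1+\epsilon)\rho}
\]
for all $d$. As $\epsilon$ was arbitrary, $A(d)\le d^{(\rho+o(1))d}$.

For the lower bound, let $\Pi$ be the product of the primes in $P$. There are
$d^{\rho d}$ ordered $d$-tuples of positive divisors of $\Pi^{d-1}$, and their
sums are at most $d\,\Pi^d$. So some integer $n$ is the sum of at least
$d^{\rho d}/(d\,\Pi^d)=d^{(\rho-o(1))d}$ of them. These tuples are
nondegenerate solutions of~\eqref{EQ:unit} with $a_1=\cdots=a_d=1/n$.
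\end{proof}

\end{document}
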